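\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{corC}{Corollary~C}
\newtheorem*{corD}{Corollary~D}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
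\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator*{\mean}{mean}

\begin{document}

\title[Central Hecke $L$-values in two-variable families]{On the non-vanishing of central Hecke $L$-values in two-variable $p$-adic families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R42; Secondary 11G40, 11R23}
\keywords{Hecke characters, central $L$-values, $p$-adic $L$-functions, complex multiplication, growth number conjecture}

\begin{abstract}
We prove that, in the range of interpolation of Katz's two-variable $p$-adic $L$-function of an imaginary quadratic field $K$, all but finitely many central zeros are forced by the sign of the functional equation. Both the infinity type and the ramification at the odd split prime $p$ are allowed to vary. For a fixed infinity type the same holds with arbitrary ramification at any finite set of primes. This gives the boundedness of Selmer ranks predicted by Mazur's growth number conjecture for elliptic curves with complex multiplication by $K$. The proof rests on a count, uniform in the character, of lattice points on the $p$-adic curve cut out by a ray class character.
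\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivating question}

Let $K$ be an imaginary quadratic field with ring of integers $\cO$, and let $\psi$ be a unitary Hecke character of $K$ of conductor $\ff$. We say that $\psi$ has \emph{type} $k$ if
\[
\psi(\alpha\cO)=(\alpha/|\alpha|)^k\quad\textrm{for }\alpha\equiv 1\pmod{\ff}.
\]
Throughout, $k$ is a positive odd integer, so that the center $s=1/2$ is a critical point of $L(s,\psi)$. The characters of CM elliptic curves have type $1$. Write $c$ for complex conjugation on $K$, and call $\psi$ \emph{self-dual} if $\psi^c=\ol\psi$. The root number $W(\psi)$ of a self-dual character is $\pm1$, and the functional equation gives
\begin{equation}\label{eq:forced}
\textrm{$\psi$ self-dual and $W(\psi)=-1$}\quad\Longrightarrow\quad L(1/2,\psi)=0.
\end{equation}
We call the zeros in \eqref{eq:forced} \emph{forced}, and all other central zeros \emph{unforced}. CM elliptic curves of rank $2$ show that unforced zeros exist, but one expects them to be sporadic.

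The basic results in this direction date from the 1980s. Greenberg \cite{Gr83,Gr85} obtained the finiteness of the set of unforced zeros when the type varies and the conductor is bounded. Rohrlich fixed the character of an elliptic curve and let the conductor grow, twisting either by anticyclotomic characters \cite{Ro-anti} or by Dirichlet characters \cite{Ro-cyc}. For general ray class twists, his work \cite{Ro-div} bounds the order of vanishing on average.

If $p$ splits in $K$, the characters of conductor dividing $Np^\infty$ are points of a two-dimensional $p$-adic space, and their central values are interpolated by Katz's $p$-adic $L$-function \cite{Katz}. Each of the finiteness results above concerns finitely many lines in this space.

\begin{question}\label{q}
Let $p$ be a prime split in $K$ and let $N$ be a positive integer. Among \emph{all} characters of odd type and conductor dividing $Np^\infty$, are there only finitely many with an unforced central zero?
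\end{question}

We show that the answer is yes for every odd split prime $p$.

\subsection{A conjecture of Mazur on $\Z_p$-extensions}

Already for type $1$, Question~\ref{q} contains a case of a conjecture from \cite[\S18]{Mazur}. Let $E/\Q$ be an elliptic curve with good ordinary reduction at $p$, and let $K_\infty=\bigcup_nK_n$ be a $\Z_p$-extension of $K$. By Mazur's control theorem there is an integer $a\geqslant0$, the \emph{growth number}, such that
\[
\corank_{\Z_p}\Sel_{p^\infty}(E/K_n)=ap^n+O(1).
\]

\begin{conj}[Mazur]\label{conj}
If $K_\infty$ is not the anticyclotomic $\Z_p$-extension of $K$, then $a=0$.
\end{conj}

Mazur also predicts the value of $a$ for the anticyclotomic extension, which we do not discuss. The $\Z_p$-extensions of $K$ are parametrized by $\mathbf{P}^1(\Q_p)$. Conjecture~\ref{conj} holds for the cyclotomic one by \cite{Ro-cyc,Kato}, and the required non-vanishing is also known for those ramified at only one of two primes above $p$ (see \cite{Xu}). The results we know of that cover all $\Z_p$-extensions at once require hypotheses on ranks, $p$-adic heights or Iwasawa invariants; see \cite{GHKL,KL,Lim}.

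\subsection{Main results}

\begin{thmA}
Let $p$ be an odd prime split in $K$ and let $N$ be a positive integer. Among the unitary Hecke characters of $K$ of arbitrary positive odd type and conductor dividing $Np^\infty$, only finitely many have an unforced central zero.
\end{thmA}

Equivalently, consider the newforms with complex multiplication by $K$, of any even weight and any character, whose level divides $Np^\infty$. If we leave aside those with trivial character and sign $-1$, only finitely many have vanishing central value.

The first part of the proof treats a fixed type, and there no condition on the primes is needed.

\begin{thmB}
Let $P$ be a finite set of primes and let $k$ be a positive odd integer. Among the unitary Hecke characters of $K$ of type $k$ which are unramified outside $P$, only finitely many have an unforced central zero.
\end{thmB}

Combined with Kato's work, Theorem~B settles Conjecture~\ref{conj} for curves with complex multiplication by $K$, whatever their rank and their reduction at $p$.

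\begin{corC}
Let $E/\Q$ be an elliptic curve with complex multiplication by an order in $K$, and let $p$ be any prime. In every $\Z_p$-extension of $K$ other than the anticyclotomic one, the corank of $\Sel_{p^\infty}(E/K_n)$ and the rank of $E(K_n)$ are bounded.
\end{corC}

The next corollary applies in particular to the division towers of $E$. Let $K^P$ be the maximal abelian extension of $K$ unramified outside $P$, and let $H^P\subset K^P$ be the subfield cut out by the characters trivial on $\A_\Q^\times$, that is, by the ring class characters.

\begin{corD}
For $E$ as in Corollary~C and any finite set $P$ of primes, the group $E(K^P)/E(H^P)$ has finite rank.
\end{corD}

\begin{rem}
We do not prove the common generalization of Theorems~A and~B, in which the type is unbounded and the conductor grows at a non-split prime or at several primes. Conjecture~\ref{conj} remains open for curves without complex multiplication by $K$. The proofs go by contradiction and give no bound on the exceptional sets.
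\end{rem}

\subsection{Outline of the proofs}

\begin{itemize}
\item \emph{Step 1: Root numbers along a Galois orbit.}
\end{itemize}

As in Rohrlich's papers, a central zero propagates to a Galois orbit $\{\psi\xi^x\}_x$, over which we average the approximate functional equation. On local units close to $1$ we have $\xi(u)=e(\tau(\log u)/m)$ for an integer $m$ and a linear form $\tau$, which records the direction of the orbit. Factor
\[
m=m_+m_-,\qquad m_-=\gcd(\tau(1),m),
\]
so that $m_+$ measures the distance from the anticyclotomic direction. In \S\ref{sec:root} we compute $W(\psi\xi^x)$ and find that its Fourier coefficients are $O(m_+^{-1/2})$.

\begin{itemize}
\item \emph{Step 2: Counting in the kernel of $\xi$.}
\end{itemize}

The average involves the $\alpha\in\cO$ of size up to about $m^{1/2}$ with $\tau(\log\alpha)$ prescribed modulo $m$. For general $\tau$ this condition is not algebraic. In \S\ref{sec:count} we count such $\alpha$ uniformly in $\tau$, by the simplest case of the determinant method of Bombieri--Pila \cite{BP} in the $p$-adic form due to Heath-Brown \cite{HB}. If $m_+\geqslant m^{1/5}$, the count shows that the average is close to $1$ once finitely many Euler factors are removed. If $m_+<m^{1/5}$, both halves of the approximate functional equation can contribute, and we show that they cancel only in the situation \eqref{eq:forced}. This gives Theorem~B.

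\begin{itemize}
\item \emph{Step 3: Varying the type.}
\end{itemize}

A Galois orbit is too small for Step~2 when the type is large compared with the conductor. We therefore use Katz's measure to pass between different types, as Greenberg did. A variant of results of Monsky \cite{Monsky} and Serban \cite{Serban} shows that any sequence of zeros of distinct types has a subsequence on a single translate of the anticyclotomic line. The measure then vanishes on that translate, and Theorem~B applies.

\section{Root numbers in Galois orbits}\label{sec:root}

This section attaches invariants to a sequence of Hecke characters and describes the root numbers of their conjugates.

\subsection{Notation and definitions}

Let $D$ be the absolute value of the discriminant of $K$. For $\psi$ of type $k$ and conductor $\ff$, put $Q=D\,\N\ff$ and set $\psi(\fa)=0$ if $\fa$ is not prime to $\ff$. The function $\Lambda(s,\psi)=Q^{s/2}(2\pi)^{-s}\Gamma(s+k/2)L(s,\psi)$ is entire and satisfies $\Lambda(s,\psi)=W(\psi)\Lambda(1-s,\ol\psi)$. Hence for every $X>0$ we have (see \cite[\S5.2]{IK})
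\begin{equation}\label{eq:afe}
L(1/2,\psi)=\sum_{\fa}\frac{\psi(\fa)}{\N\fa^{1/2}}V\Bigl(\frac{\N\fa}{X}\Bigr)+W(\psi)\sum_{\fa}\frac{\ol\psi(\fa)}{\N\fa^{1/2}}V\Bigl(\frac{X\,\N\fa}{Q}\Bigr),
\end{equation}
where $\fa$ runs over the nonzero integral ideals and
\[
V(u)=\Gamma\Bigl(\frac{k+1}{2}\Bigr)^{-1}\int_{2\pi u}^\infty e^{-y}y^{(k-1)/2}\,dy.
\]
The function $V$ is smooth on $[0,\infty)$, decreases from $V(0)=1$, and decays exponentially.

The series $\theta_\psi=\sum_\fa\psi(\fa)\N\fa^{k/2}q^{\N\fa}$ is a newform of weight $k+1$ with central value $L(1/2,\psi)$. By a theorem of Shimura \cite[Thm.~1]{Shimura}, the central value of a newform of even weight vanishes if and only if that of each of its $\mathrm{Aut}(\bC)$-conjugates does.

Fix a non-empty finite set $P$ of primes. Put
\[
\Z_P=\prod_{p\in P}\Z_p,\qquad\Q_P=\prod_{p\in P}\Q_p,\qquad\cO_p=\cO\otimes\Z_p,\qquad\cO_P=\cO\otimes\Z_P.
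\]
Let $e_p$ be the local components of the standard character of $\A_\Q/\Q$, and put $e_v=e_p\circ\Tr_{K_v/\Q_p}$ for $v\mid p$. The character $e=\prod_{p\in P}e_p$ of $\Q_P$ has kernel $\Z_P$. We write $\chi_P$ for the restriction of a Hecke character $\chi$ to $\cO_P^\times$. If $\chi$ has finite order and is unramified outside $P$, then $\chi(\alpha\cO)=\chi_P(\alpha)^{-1}$ for $\alpha$ prime to $P$. Finally, $\mean_x$ denotes the limit of the averages over $x=0,1,\dots,n$ as $n\to\infty$.

\subsection{Sequences of characters}\label{ss:seq}

From here to the end of \S\ref{sec:moment}, the letter $\psi$ denotes a member of an infinite sequence of distinct characters of a fixed type $k$, unramified outside $P$. We suppress the index, take limits along the sequence, and pass to subsequences freely. Implied constants do not depend on the member.

The group $\Gal(K^P/K)$ has finite torsion subgroup, with quotient isomorphic to $\prod_{p\in P}\Z_p^2$. After passing to a subsequence we may write
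\[
\psi=\lambda\chi,
\]
where $\lambda$ is fixed and $\chi$ is a finite order character of this quotient. The $p$-primary component of $\chi$ is then unramified outside $p$. We may also assume that each place $v$ above $P$ is of one of two kinds:
\begin{itemize}
\item \emph{bounded}: the restriction of $\chi_v$ to $\cO_v^\times$ does not depend on the member;
\item \emph{deep}: the conductor exponent of $\chi_v$ tends to infinity.
\end{itemize}
We discard finitely many members so that at deep places this exponent is as large as needed, and in particular exceeds that of $\lambda_v$. The group $\cI$ of fractional ideals prime to the conductor of $\psi$ is then independent of the member.

For $v\mid p\in P$, choose $\gamma_v\in K_v$ such that
\[
\chi_v(u)=e_v(\gamma_v\log u)\quad\textrm{for }u\in1+p^2\cO_v,
\]
with $\gamma_v$ independent of the member if $v$ is bounded. Put $\gamma=(\gamma_v)_v$. Now fix a positive integer $M$, composed of primes in $P$ and independent of the member, such that:
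\begin{itemize}
\item[(M1)] $p^4\mid M$ for all $p\in P$, and $\lambda_P$ is trivial on $1+M\cO_P$;
\item[(M2)] if $v$ is bounded, then $\chi_v^M$ is unramified and $M\gamma_v\in\cO_v$;
\item[(M3)] for each $t\in1+M\Z_P$, some automorphism of $\bC$ fixes the numbers $\lambda(\fa)\N\fa^{k/2}$ and raises to the power $t$ all roots of unity whose order is composed of primes in $P$.
\end{itemize}
The last condition can be met because the numbers $\lambda(\fa)\N\fa^{k/2}$ generate a number field.

The linear map $\cO_P\to\Q_P/\Z_P$ given by $y\mapsto\Tr(M\gamma y)$ has image $m^{-1}\Z_P/\Z_P$ for a positive integer $m$ composed of primes in $P$. Write this map as $y\mapsto\tau(y)/m$ with a \emph{surjective} linear form $\tau\colon\cO_P\to\Z_P$. Setting $\xi=\chi^M$, we have
\begin{equation}\label{eq:xi}
\xi_P(u)=e\bigl(\tau(\log u)/m\bigr)\quad\textrm{for }u\in1+M\cO_P.
\end{equation}
Let $m_-$ be the largest divisor of $m$ dividing $\tau(1)$, and put
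\[
m_+=m/m_-,\qquad M'=2\cdot\#(\Z/M\Z)^\times,\qquad m_0=m_-/\gcd(m_-,M'),\qquad\rho=\xi^{M'm_+}.
\]
Note that $\tau(1)/m_-$ is a unit at the primes dividing $m_+$, and that $m_0\asymp m_-$. The characters $\xi$ and $\rho$ are unramified outside the deep places, so they are defined on $\cI$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item For each integer $x\geqslant0$, the character $\psi\xi^x$ has the same conductor as $\psi$. If $L(1/2,\psi)=0$, then $L(1/2,\psi\xi^x)=0$.
\item The character $\xi^{M'm_+/2}$, whose square is $\rho$, is trivial on $\A_\Q^\times$.
\item If $u\in1+M\cO_P$ and $\rho_P(u)=1$, then $u\in\Z_P+m_0\cO_P$.
\item We have $m_-^2\ll Q\ll m^2$, and $m\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\psi\xi^x=\lambda\chi^t$ with $t=1+Mx$, and the claim on conductors is clear at both kinds of places. By (M3), some conjugate of $\theta_\psi$ has the same Hecke eigenvalues outside $P$ as $\theta_{\lambda\chi^t}$, and hence equals it. Now apply Shimura's theorem.

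(2) By \eqref{eq:xi}, the character $\xi^{m_+}$ is trivial on $1+M\Z_P$. Thus $\xi^{M'm_+/2}$ is trivial on $\widehat\Z^\times$, hence on $\A_\Q^\times=\Q^\times\mathbf{R}_{>0}\widehat\Z^\times$.

(3) The hypothesis says that $m_0\mid\tau(\log u)$. Let $1,\omega$ be a basis of $\cO$, and write $\log u=a+b\omega$ with $a,b\in M\Z_P$. Since $m_0\mid\tau(1)$ and $\tau$ is surjective, $\tau(\omega)$ is a unit modulo $m_0$, and so $m_0\mid b$. Then $\exp(a)\in\Z_P$ and $\exp(b\omega)\in1+m_0\cO_P$.

(4) The character $\psi_P$ is trivial on $1+mM\cO_P$, so $Q\ll m^2$. Only finitely many characters of type $k$ have a given conductor, so $m\to\infty$. The conductor of $\rho$ divides that of $\psi$, and it is stable under $c$ because $\rho^c=\rho^{-1}$ by (2). It is therefore a positive integer $f$ times a product of distinct ramified primes, and $Q\geqslant f^2$. Applying (3) to $1+fDM\omega$ gives $m_0\mid fDM$, whence $f\gg m_-$.
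\end{proof}

\subsection{The variation of the root number}

Consider the power series
\[
g(x)=\frac{(1+Mx)\log(1+Mx)-Mx}{M}=\sum_{j\geqslant2}\frac{(-1)^jM^{j-1}}{j(j-1)}x^j.
\]
Its coefficients lie in $\Z_P$ and tend to $0$, and $g'(x)=\log(1+Mx)$.

\begin{prop}\label{prop:root}
There is a complex number $\zeta$ of absolute value $1$, depending on $\psi$, such that
\[
W(\psi\xi^x)=W(\psi)\,\zeta^x\,e\bigl(-\tau(1)g(x)/m\bigr)\quad\textrm{for all integers }x\geqslant0.
\]
\end{prop}

\begin{proof}
Put $t=1+Mx$. The root number is the product of the local constants $\varepsilon(1/2,\psi_v\xi_v^x,e_v)$, for which we refer to \cite[\S3]{Tate}. The archimedean constant does not depend on $x$. At a finite place which is not deep, $\xi_v$ is unramified, so the local constant is its value at $x=0$ times $\zeta_v^x$, where $|\zeta_v|=1$ and $\zeta_v=1$ for almost all $v$.

At a deep place $v$ we use the classical method of stationary phase. Let $a$ be the conductor exponent of $\chi_v$ and $d$ the exponent of the different of $K_v$, so that $\ord_v\gamma_v=-a-d$. Put $\mu_t=\lambda_v\chi_v^t$. Then $\mu_t(u)=e_v(t\gamma_v\log u)$ on $1+M\cO_v$, and up to a factor independent of $t$ the local constant is
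\[
\mu_t(t\gamma_v)^{-1}\int_{\cO_v^\times}\mu_t(u)^{-1}e_v(t\gamma_vu)\,du.
\]
Let $\nu=\ord_v2$ and $b=\lceil a/2\rceil+\nu$. If $\ord_vz\geqslant b$, then $\mu_t(1+z)=e_v(t\gamma_vz)$, so replacing $u$ by $u(1+z)$ multiplies the integrand by $e_v(t\gamma_vz(u-1))$. Averaging over such $z$, we may restrict the integral to $u=1+y$ with $\ord_vy\geqslant a-b$. As $a$ is large, these $u$ lie in $1+M\cO_v$, and the integrand is
\[
e_v(t\gamma_v)\cdot e_v\bigl(t\gamma_v(y-\log(1+y))\bigr).
\]
Here
\[
\ord_v\bigl(\gamma_v(y-\log(1+y))\bigr)\geqslant-a-d+2(a-b)-\nu\geqslant-d-1-3\nu,
\]
while $\ord_v(t-1)\geqslant1+3\nu$ by (M1). So the second factor is independent of $t$. The ratio of the local constants at $t$ and at $1$ is therefore
\[
\frac{\mu_1(\gamma_v)}{\mu_t(t\gamma_v)}\,e_v\bigl((t-1)\gamma_v\bigr)=\chi_v(\gamma_v)^{-Mx}\,e_v\bigl(-M\gamma_vg(x)\bigr).
\]
At bounded places $e_v(M\gamma_vg(x))=1$ by (M2). Hence the product of the factors $e_v(-M\gamma_vg(x))$ over the deep places is $e(-\tau(1)g(x)/m)$.
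\end{proof}

\begin{cor}\label{cor:root}
Put $\zeta_1=\zeta^{M'm_+}$.
\begin{enumerate}
\item For all integers $x,y\geqslant0$ we have $W(\psi\xi^x\rho^y)=W(\psi\xi^x)\zeta_1^y$.
\item For $\fa\in\cI$, put $w(\fa)=\mean_xW(\psi\xi^x)\xi(\fa)^{-x}$. Then $w(\fa)\ll m_+^{-1/2}$, and $w(\fa)=0$ unless $\rho(\fa)=\zeta_1$.
\end{enumerate}
\end{cor}

\begin{proof}
The function $x\mapsto e(-\tau(1)g(x)/m)$ has period $m_+$. This gives (1), and shows that $w(\fa)=0$ unless $(\zeta/\xi(\fa))^{m_+}=1$, in which case $\rho(\fa)=\zeta_1$. In that case $w(\fa)/W(\psi)$ is a product, over the prime powers $p^n$ exactly dividing $m_+$, of sums
\[
p^{-n}\sum_{x\bmod p^n}e_p\Bigl(\frac{ug(x)+jx}{p^n}\Bigr)\qquad(u\in\Z_p^\times,\ j\in\Z_p).
\]
Let $n'=\lceil n/2\rceil$. Replacing $x$ by $x+p^{n'}y$ and averaging over $y$, we may restrict to the $x$ with $u\log(1+Mx)+j\equiv0\pmod{p^{n-n'}}$. The proportion of such $x$ is at most $Mp^{n'-n}\ll p^{-n/2}$.
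\end{proof}

\section{Lattice points on $p$-adic curves}\label{sec:count}

We now bound the number of small ideals on which $\xi$ or $\rho$ takes a given value.

\subsection{The determinant estimate}

For $a_0\in\Z_P$ and $Y\geqslant1$, put
\[
S=\bigl\{\alpha\in\cO\;:\;\alpha\equiv1\ (\mathrm{mod}\ M),\ \ |\alpha|\leqslant Y,\ \ \tau(\log\alpha)\equiv a_0\ (\mathrm{mod}\ m)\bigr\}.
\]
We view $S$ as a subset of the real plane $\bC$. All estimates are uniform in $a_0$ and $Y$.

\begin{lem}\label{lem:line}
Every line contains $O(1+Ym_+^{-1/2})$ points of $S$.
\end{lem}

\begin{proof}
We may assume that the line contains two points of $S$. Let $\alpha_0$ be one of them, and let $\delta\in\cO$ be a primitive lattice vector in the direction of the line. Put $y=\delta/\alpha_0\in\cO_P$. Each point of $S$ on the line is $\alpha_0+t\delta$ with $t\in M\Z$, $|t|\leqslant2Y/|\delta|$ and
\begin{equation}\label{eq:line}
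t\,h(t)\equiv0\pmod m,\qquad\textrm{where }h(t)=\sum_{j\geqslant1}\frac{(-1)^{j-1}}{j}\tau(y^j)t^{j-1}.
\end{equation}
Since $y^2=\Tr(y)y-\N(y)$, the ideal of $\Z_P$ generated by $\tau(y)$ and $\tau(y^2)$ contains $\tau(y^j)$ for all $j\geqslant1$, and it also contains $\N(y)\tau(1)$. Let $d$ be the largest divisor of $m$ dividing both $\tau(y)$ and $\tau(y^2)$. Then $d$ divides $\N(\delta)\tau(1)$, and so
\begin{equation}\label{eq:d}
d\leqslant|\delta|^2m_-.
\end{equation}

Fix $p\in P$, and put $n=\ord_pm$ and $a=\ord_pd$. We claim that the solutions $t\in M\Z$ of \eqref{eq:line} lie in at most two classes modulo $p^{\lceil(n-a)/2\rceil}$. This is vacuous if $a=n$, so let $a<n$. If $\ord_p\tau(y)=a$, then $\ord_ph(t)=a$ because $p^4\mid t$, and hence $\ord_pt\geqslant n-a$. Otherwise $\ord_p\tau(y^2)=a$. For $t,t'\in M\Z$ the term $j=2$ then dominates in $h(t)-h(t')$, which gives
\[
\ord_p\bigl(h(t)-h(t')\bigr)=\ord_p(t-t')+a-\ord_p2.
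\]
Every solution has $\ord_pt\geqslant(n-a)/2$ or $\ord_ph(t)\geqslant(n+a)/2$, and by the last formula any two solutions of the second kind satisfy $\ord_p(t-t')\geqslant(n-a)/2$. The claim follows.

Thus $t$ lies in at most $2^{\#P}$ classes modulo an integer which is at least $(m/d)^{1/2}$. By \eqref{eq:d} this is at least $m_+^{1/2}/|\delta|$. Since $|t|\leqslant2Y/|\delta|$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:cover}
There is a constant $c_0>0$ such that, if $Y^2\leqslant c_0\,m\,m_+^{1/2}$, then $S$ is covered by $O(1+(Y^2/m_-)^{1/3})$ lines.
\end{lem}

\begin{proof}
Let $\det$ be the determinant with respect to a $\Z$-basis of $\cO$, extended to $\cO_P$. Choose a $\Z_P$-basis $\beta,\beta'$ of $\cO_P$ with $\tau(\beta)=0$ and $\tau(\beta')=1$. The linear form $\det(\,\cdot\,,\beta)$ is a unit multiple of $\tau$, so $m_-$ divides $\det(1,\beta)$. Every power of $\beta$ lies in $\Z_P+\Z_P\beta$, and hence
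\begin{equation}\label{eq:beta}
m_-\mid\det(\beta^i,\beta^j)\quad\textrm{for all }i,j\geqslant0.
\end{equation}

Let $r$ be a positive integer with $r^2\mid m_+$. For $\alpha\in S$, the $\beta$-coordinate of $\log\alpha$ lies in $M\Z_P$. Its class modulo $rM$ divides $S$ into at most $r$ subsets. If $\alpha_0,\alpha_1,\alpha_2$ lie in the same subset, then $\log(\alpha_i/\alpha_0)=s_i\beta+s_i'\beta'$ with $s_i\in rM\Z_P$ and $s_i'\in m\Z_P\cap M\Z_P$. Therefore
\[
\frac{\alpha_i}{\alpha_0}-1\equiv E_i:=\sum_{j\geqslant1}\frac{s_i^j}{j!}\beta^j\pmod{m\cO_P},\qquad\textrm{with }\frac{s_i^j}{j!}\in r^j\Z_P.
\]
Since $\det(\beta,\beta)=0$, it follows from \eqref{eq:beta} that $m_-r^3$ divides $\det(E_1,E_2)$. As $E_i\in r\cO_P$ and $r\mid m$, we also have
\[
\det(\alpha_1-\alpha_0,\alpha_2-\alpha_0)\equiv\N(\alpha_0)\det(E_1,E_2)\pmod{mr},
\]
and $m_-r^3$ divides $mr$. So the left side is an integer divisible by $m_-r^3$. Its absolute value is at most $C_0Y^2$, with $C_0$ depending only on $K$. If $m_-r^3>C_0Y^2$, it must vanish, and each of the subsets lies on a line.

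The largest $r$ with $r^2\mid m_+$ is at least $(m_+/M)^{1/2}$, so it satisfies $m_-r^3>C_0Y^2$ if $c_0$ is small enough. Take the least $r$ with $r^2\mid m_+$ satisfying this inequality. Either $r=1$, or the inequality fails for $r/p$ with some $p\in P$. In both cases $r\ll1+(Y^2/m_-)^{1/3}$.
\end{proof}

To pass to ideals, fix integral representatives $\fb_1,\dots,\fb_h$ of the ray classes modulo $M$. For each integral ideal $\fa$ prime to $P$ there is an index $i$ such that
\begin{equation}\label{eq:ray}
\fa\fb_i=\alpha\cO,\qquad\alpha\in\cO,\qquad\alpha\equiv1\ (\mathrm{mod}\ M).
\end{equation}
Then $|\alpha|^2\asymp\N\fa$ and $\xi(\fa)=\xi(\fb_i)^{-1}\xi_P(\alpha)^{-1}$, and likewise for $\rho$.

\begin{prop}\label{prop:kernel}
Suppose that $m_+\geqslant m^{1/5}$ and that $m$ is large. Then for $z\geqslant1$,
\[
\sum_{\substack{z<\N\fa\leqslant m^{21/20}\\ \fa\textrm{ prime to }P,\ \xi(\fa)=1}}\N\fa^{-1/2}\ll z^{-1/6}+m^{-1/60}\log m.
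\]
\end{prop}

\begin{proof}
For $Y^2\ll m^{21/20}$ the hypothesis of Lemma~\ref{lem:cover} holds. Together with Lemma~\ref{lem:line} it gives
\[
\#S\ll Y^{2/3}+Ym_+^{-1/2}+Y(Y^2/m)^{1/3}m_+^{-1/6}\ll Y^{2/3}+Ym^{-1/60}.
\]
By \eqref{eq:xi} and \eqref{eq:ray}, for $T\leqslant m^{21/20}$ the sum has $O(T^{1/3}+T^{1/2}m^{-1/60})$ terms with $\N\fa\leqslant T$. Now sum over dyadic ranges.
\end{proof}

\subsection{The level sets of $\rho$}

Call an integral ideal in $\cI$ \emph{primitive} if it is not divisible by any integer $n>1$ prime to $P$. Each integral ideal in $\cI$ is uniquely of the form $n\fa$, with $n\geqslant1$ prime to $P$ and $\fa$ primitive. By Lemma~\ref{lem:basic}(2) we have $\rho(n\fa)=\rho(\fa)$.

\begin{prop}\label{prop:level}
Uniformly for $\vartheta\in\bC^\times$ and $z,T\geqslant1$,
\[
\sum_{\substack{z\leqslant\N\fa\leqslant T\\ \fa\textrm{ primitive},\ \rho(\fa)=\vartheta}}\N\fa^{-1/2}\ll z^{-1/4}+\frac{T^{1/2}}{m_-}.
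\]
\end{prop}

\begin{proof}
Write $\fa=\fd\fa'$, with $\fd$ composed of primes above $P$ and $\fa'$ prime to $P$, and apply \eqref{eq:ray} to $\fa'$. Fix $\fd$ and the index $i$. Then $\rho_P(\alpha)$ is fixed. By Lemma~\ref{lem:basic}(3), if $\alpha_0$ is one of the elements that occur, they all lie in the lattice $\cO\cap\alpha_0(\Z_P+m_0\cO_P)$, which has index $m_0$ in $\cO$.

Let $\mathcal{L}$ be the real line spanned by a shortest nonzero vector of this lattice. For every $Y>0$, the lattice has $O(Y^2/m_0)$ points outside $\mathcal{L}$ of absolute value at most $Y$. Indeed, there are none if $Y$ is less than the second successive minimum, and otherwise this is the usual bound for all its points in the disc. So the ideals with $\alpha\notin\mathcal{L}$ contribute $O(\N\fd^{-1/2}T^{1/2}/m_-)$.

The ideals $\fa'$ with $\alpha\in\mathcal{L}$ are rational multiples of one another, so at most one of them is primitive. It contributes at most $(z\,\N\fd)^{-1/4}$, since $\N\fa\geqslant\max(z,\N\fd)$. The result follows because $\sum_\fd\N\fd^{-1/4}$ converges.
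\end{proof}

Let $\cH=\{\fh\in\cI:\fh^c=\fh\}$.

\begin{lem}\label{lem:rel}
The character $\rho$ is trivial on $\cH$. Suppose that $\ord_pm_-\to\infty$ for some $p\in P$. Then for each $\fa\in\cI\smallsetminus\cH$ we have $\rho(\fa)\neq1$ for all but finitely many members of the sequence.
\end{lem}

\begin{proof}
For $\fh\in\cH$, Lemma~\ref{lem:basic}(2) gives $\rho(\fh)=\xi^{M'm_+/2}(\fh\fh^c)=1$.

If $\ord_pm_-\to\infty$, then by Lemma~\ref{lem:basic}(3) the character $\rho$ is eventually ramified at some place above $p$, and hence at all of them, since $\rho^c=\rho^{-1}$. These places are therefore deep, and every $\fa\in\cI$ is prime to $p$. Some positive power of $\fa$ has a generator $\alpha\in K^\times$ whose image at $p$ lies in $1+M\cO_p$.

Suppose that $\rho(\fa)=1$. The $p$-primary component of $\rho$ is then trivial on $\fa$. This component is unramified outside $p$ and agrees with $\rho$ on $\cO_p^\times$, so $\rho$ is trivial on the image of $\alpha$ in $\cO_p^\times$. By Lemma~\ref{lem:basic}(3), $\alpha\in\Z_p+m_0\cO_p$. If this holds for infinitely many members, then $\alpha\in\Z_p$, so $\alpha^c=\alpha$ and $\fa\in\cH$.
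\end{proof}

\section{First moments over Galois orbits}\label{sec:moment}

Here we prove Theorem~B. Enlarging $P$, we may assume that it is non-empty. Suppose that the theorem is false, and apply \S\ref{ss:seq} to an infinite sequence of distinct characters with an unforced central zero. By Lemma~\ref{lem:basic}(1),
\begin{equation}\label{eq:vanish}
L(1/2,\psi\xi^x)=0\quad\textrm{for all }x\geqslant0.
\end{equation}
After passing to a subsequence, either $m_+\geqslant m^{1/5}$ for all members or $m_+<m^{1/5}$ for all members. We derive a contradiction in each case.

\subsection{Orbits far from the anticyclotomic direction}

Assume that $m_+\geqslant m^{1/5}$. Fix a real number $z$ exceeding the norms of the primes above $P$, and let $\mathfrak{z}$ be the product of the prime ideals in $\cI$ of norm at most $z$. Put $X=m^{31/30}$.

For each divisor $\fb$ of $\mathfrak{z}$, apply \eqref{eq:afe} to $\psi\xi^x$ with parameter $X/\N\fb$, and multiply by $\mu(\fb)\psi\xi^x(\fb)\N\fb^{-1/2}$, where $\mu$ is the M\"obius function. Summing over $\fb$, taking the mean over $x$, and using \eqref{eq:vanish}, we get
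\begin{equation}\label{eq:moll}
0=\sum_{\substack{(\fa,\mathfrak{z})=1\\ \xi(\fa)=1}}\frac{\psi(\fa)}{\N\fa^{1/2}}V\Bigl(\frac{\N\fa}{X}\Bigr)
+\sum_{\fb\mid\mathfrak{z}}\frac{\mu(\fb)\psi(\fb)}{\N\fb^{1/2}}\sum_{\fa}\frac{\ol\psi(\fa)\,w(\fa\fb^{-1})}{\N\fa^{1/2}}V\Bigl(\frac{X\,\N\fa}{Q\,\N\fb}\Bigr),
\end{equation}
where $\fa$ runs over integral ideals in $\cI$.

In the first sum, $\fa=\cO$ contributes $1+o(1)$. All other $\fa$ are prime to $P$ and have norm greater than $z$. Those with $\N\fa>m^{21/20}$ contribute $o(1)$, by the decay of $V$. By Proposition~\ref{prop:kernel}, the first sum is therefore $1+O(z^{-1/6})+o(1)$, with an implied constant independent of $z$.

In the second sum $Q/X\ll m^{29/30}$, so the terms with $\N\fa>m^{59/60}$ contribute $o(1)$. By Corollary~\ref{cor:root}(2), only ideals with $\rho(\fa)=\zeta_1\rho(\fb)$ occur, and $w(\fa\fb^{-1})\ll m_+^{-1/2}$. Writing $\fa$ as an integer times a primitive ideal and using Proposition~\ref{prop:level}, we bound the remaining terms, for each of the finitely many $\fb$, by a constant times
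\[
m_+^{-1/2}\Bigl(1+\frac{m^{59/120}}{m_-}\Bigr)\log m\leqslant\bigl(m^{-1/10}+m^{-1/120}\bigr)\log m=o(1).
\]
In the limit, \eqref{eq:moll} becomes $0=1+O(z^{-1/6})$. This is false for large $z$.

\subsection{Orbits close to the anticyclotomic direction}

Assume now that $m_+<m^{1/5}$, so that $m_->m^{4/5}$. Passing to a subsequence, we may assume that the hypothesis of Lemma~\ref{lem:rel} holds. For each member choose an arbitrary integer $x\geqslant0$, and put $\psi'=\psi\xi^x$.

For positive integers $n$ prime to $P$, put $\kappa(n)=\psi'(n\cO)=\psi'_P(n)^{-1}$. If $n\equiv1\pmod{Mm_+}$, then $\lambda_P(n)=1$ and $\chi_P(n)=e(\tau(1)\log(n)/(Mm))=1$. Thus $\kappa$ is a Dirichlet character modulo $Mm_+$. It is odd, because $\psi'_P(-1)=(-1)^k$. By the classical lower bounds at $s=1$, including Siegel's theorem (see \cite[Ch.~5]{IK}),
\begin{equation}\label{eq:siegel}
|L(1,\kappa)|\gg m^{-1/100}.
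\end{equation}
For $\vartheta\in\bC^\times$, define
\[
A(\vartheta)=\sum_{\substack{\fa\textrm{ primitive},\ \rho(\fa)=\vartheta\\ \N\fa\leqslant m^{1/5}}}\frac{\psi'(\fa)}{\N\fa^{1/2}},\qquad\textrm{and put}\quad\Omega=W(\psi')\frac{\ol{L(1,\kappa)}}{L(1,\kappa)}.
\]
Note that $|\Omega|=1$.

\begin{lem}\label{lem:A}
Uniformly for $\fb\in\cI$,
\[
A\bigl(\rho(\fb)\bigr)+\Omega\,\ol{A\bigl(\zeta_1\rho(\fb)^{-1}\bigr)}=o(1).
\]
\end{lem}

\begin{proof}
Apply \eqref{eq:afe} to $\psi'\rho^y$ with $X=Q^{1/2}$, multiply by $\rho(\fb)^{-y}$, and take the mean over $y$. By \eqref{eq:vanish} and Corollary~\ref{cor:root}(1),
\begin{equation}\label{eq:B}
B\bigl(\rho(\fb)\bigr)+W(\psi')\,\ol{B\bigl(\zeta_1\rho(\fb)^{-1}\bigr)}=0,
\end{equation}
where
\[
B(\vartheta)=\sum_{\substack{\fa\textrm{ primitive}\\ \rho(\fa)=\vartheta}}\frac{\psi'(\fa)}{\N\fa^{1/2}}\,U\Bigl(\frac{\N\fa}{Q^{1/2}}\Bigr),\qquad U(u)=\sum_{n\geqslant1}\frac{\kappa(n)}{n}V(n^2u).
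\]
We have $U(u)\ll\log(2+1/u)$, and $U(u)$ decays exponentially as $u\to\infty$. The function $(V(y^2)-1)/y$ has bounded variation on $(0,\infty)$, and the partial sums of $\kappa$ are $O(m_+)$. So partial summation gives
\[
U(u)=L(1,\kappa)+O(m_+u^{1/2}).
\]

By Lemma~\ref{lem:basic}(4), $m^{4/5}\ll Q^{1/2}\ll m$. The terms of $B(\vartheta)$ with $\N\fa>m^{11/10}$ therefore contribute $O(m^{-1})$. By Proposition~\ref{prop:level}, those with $m^{1/5}<\N\fa\leqslant m^{11/10}$ contribute $O(m^{-1/20}\log m)$. In the remaining terms $U=L(1,\kappa)+O(m^{-1/10})$, and the sum of $\N\fa^{-1/2}$ over them is $O(1)$. Hence
\[
B(\vartheta)=L(1,\kappa)A(\vartheta)+O(m^{-1/20}\log m).
\]
Insert this in \eqref{eq:B} and divide by $L(1,\kappa)$, using \eqref{eq:siegel}.
\end{proof}

We next pass to the limit. By a diagonal argument, every subsequence has a further subsequence along which $\Omega\to\Omega_*$ and $\psi'(\fa)\to\psi_*(\fa)$ for all $\fa\in\cI$. Here $\psi_*$ is a unitary character of the abstract group $\cI$. Put
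\begin{equation}\label{eq:C}
C=\sum_{\substack{\fh\in\cH\\ \fh\textrm{ primitive}}}\frac{\psi_*(\fh)}{\N\fh^{1/2}}=\prod_{\fq}\Bigl(1+\frac{\psi_*(\fq)}{\N\fq^{1/2}}\Bigr)\prod_{p}\Bigl(1-\frac{\psi_*(\fh_p)}{\N\fh_p^{1/2}}\Bigr)^{-1}.
\end{equation}
In this formula $\fq$ runs over the prime ideals dividing $D$ and prime to $P$, the ideal $\fh_p$ is the product of the primes above $p$, and $p$ runs over the primes in $P$ with $\fh_p\in\cI$. In particular $C\neq0$.

\begin{lem}\label{lem:limit}
We have $C=-\Omega_*\ol C$, and $\psi_*(\ell\cO)=1$ for every prime $\ell\notin P$ split in $K$.
\end{lem}

\begin{proof}
Every integral ideal $\fa\in\cI$ is uniquely a product $\fa^\flat\fh$, where $\fh\in\cH$ is integral and $\fa^\flat$ is integral and prime to its conjugate. The ideal $\fa^\flat$ is the numerator of $\fa/\fa^c$, so it depends only on the coset $\fa\cH$. Moreover $\fa$ is primitive if and only if $\fh$ is.

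Fix $\fb\in\cI$ and $z\geqslant1$. By Proposition~\ref{prop:level}, the terms of any $A(\vartheta)$ with $\N\fa\geqslant z$ contribute $O(z^{-1/4})+o(1)$. By Lemma~\ref{lem:rel}, the terms of $A(\rho(\fb))$ with $\N\fa<z$ are eventually those with $\fa\in\fb\cH$. Letting $z\to\infty$, we obtain
\begin{equation}\label{eq:lim}
A(\rho(\fb))\longrightarrow
\begin{cases}
C\,\psi_*(\fa^\flat)\,\N(\fa^\flat)^{-1/2}&\textrm{if $\fb\cH$ contains an integral ideal $\fa$,}\\
0&\textrm{otherwise.}
\end{cases}
\end{equation}

Suppose that each $\fc\in\cI$ satisfied $\rho(\fc)=\zeta_1$ for only finitely many members. The same argument would give $A(\zeta_1)\to0$, and Lemma~\ref{lem:A} with $\fb=\cO$ would give $C=0$. So we may assume that $\zeta_1=\rho(\fc)$ for a fixed $\fc\in\cI$.

Now take $\fb=\cO$ in Lemma~\ref{lem:A} and compare absolute values using \eqref{eq:lim}. This shows that $\fc\in\cH$, so that $\zeta_1=1$, and then that $C=-\Omega_*\ol C$. Finally take $\fb=\fl$, where $\ell\cO=\fl\fl^c$. Since $\fl^{-1}\cH=\fl^c\cH$, we find
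\[
C\,\psi_*(\fl)=-\Omega_*\ol C\;\ol{\psi_*(\fl^c)}=C\;\ol{\psi_*(\fl^c)}.
\]
Hence $\psi_*(\fl\fl^c)=1$.
\end{proof}

\begin{proof}[End of the proof of Theorem~B]
In the above, both the subsequence and the integers $x$ were arbitrary. So for each split prime $\ell\notin P$, Lemma~\ref{lem:limit} gives
\begin{equation}\label{eq:max}
\max_{x\geqslant0}\bigl|\psi\xi^x(\ell\cO)-1\bigr|\longrightarrow0.
\end{equation}
All powers of $\xi(\ell\cO)$ are therefore eventually close to $1$, and so eventually $\xi(\ell\cO)=1$. Take a split prime $\ell\equiv1\pmod M$. By \eqref{eq:xi}, $m_+$ then divides $\log\ell$ in $\Z_P$. No component of $\log\ell$ is zero, so $m_+$ is bounded.

Now take $x=0$ throughout. The modulus of $\kappa$ is bounded, so we may assume that $\kappa$ is independent of the member. By \eqref{eq:max}, $\kappa(\ell)=1$ for all split $\ell\notin P$. By Chebotarev's theorem, the restriction of $\psi$ to $\A_\Q^\times$ is therefore trivial on norms from $K$. In other words, $\psi$ is self-dual and $\kappa$ is real.

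Since the central zero of $\psi$ is unforced, $W(\psi)=+1$, and hence $\Omega_*=1$. For $\fh\in\cH$ we have $\psi(\fh)=\psi(\fh^c)=\ol{\psi(\fh)}$, so $C$ is real. Lemma~\ref{lem:limit} now gives $C=-C$, contradicting \eqref{eq:C}.
\end{proof}

\section{Proof of the main theorem}

\subsection{Zeros of Iwasawa functions}

Let $R$ be the ring of integers of a complete discretely valued subfield of $\bC_p$, with uniformizer $\varpi$, and let $v$ be the valuation of $\bC_p$. Let $\Gamma\simeq\Z_p^2$. We view elements of $R[[\Gamma]]$ as functions on the continuous characters $\Gamma\to\bC_p^\times$. The proof of the next lemma adapts the valuation argument of \cite{Monsky}; compare \cite{Serban}.

\begin{lem}\label{lem:formal}
Let $F\in R[[\Gamma]]$ be nonzero and let $\varphi\colon\Gamma\to R^\times$ be a continuous character. Suppose that
\[
F(\varphi^{j_n}\chi_n)=0\qquad(n\geqslant1),
\]
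where the $j_n$ are distinct integers and the $\chi_n$ have finite order. Then, along a subsequence, one of the following holds:
\begin{itemize}
\item[(i)] $\chi_n$ is constant;
\item[(ii)] there is $\sigma\in\Gamma\smallsetminus\Gamma^p$ such that $\varphi(\sigma)$ is a root of unity and $\chi_n(\sigma)$ is constant.
\end{itemize}
\end{lem}

\begin{proof}
If the orders of the $\chi_n$ are bounded, then (i) holds. So assume that $\chi_n$ has order $p^{r_n}$ with $r_n\to\infty$. We may assume that $j_n\to j$ in $\Z_p$ with $j_n\neq j$. Twisting $F$ by $\varphi^j$ and replacing $j_n$ by $j_n-j$, we reduce to the case where the $j_n$ are nonzero elements of $\Z_p$ tending to $0$. We may also assume that $F\not\equiv0\pmod\varpi$.

Choose surjections $a_n\colon\Gamma\to\Z_p$ with $\ker\chi_n=a_n^{-1}(p^{r_n}\Z_p)$. By compactness we may assume that they converge to a surjection $a$. Let $\sigma,\sigma'$ be a basis of $\Gamma$ with $a(\sigma)=0$ and $a(\sigma')=1$. For large $n$, the root of unity $\chi_n(\sigma')$ has order $p^{r_n}$, and $\chi_n(\sigma)$ has order $p^{s_n}$ with $r_n-s_n\to\infty$. Put
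\[
Y=\sigma'-1,\qquad y_n=(\varphi^{j_n}\chi_n)(\sigma')-1.
\]
Since $\varphi^{j_n}\to1$, we have $v(y_n)=v(\chi_n(\sigma')-1)$ for large $n$, and this tends to $0$.

Suppose that $s_n\to\infty$ along a subsequence. Put $X=\sigma-1$ and $x_n=(\varphi^{j_n}\chi_n)(\sigma)-1$. Then $v(x_n)\to0$ and $v(y_n)/v(x_n)\to0$. Among the monomials $X^iY^l$ occurring in $F$ with a unit coefficient, choose one with $i$ minimal, and then with $l$ minimal. Then
\[
F\equiv uX^iY^l\pmod{(\varpi,\,X^{i+1},\,X^iY^{l+1})},\qquad u\in R^\times.
\]
For large $n$, the valuation of $x_n^iy_n^l$ is smaller than those of $\varpi$, $x_n^{i+1}$ and $x_n^iy_n^{l+1}$. So $F(x_n,y_n)\neq0$, a contradiction.

We may therefore assume that $\chi_n(\sigma)=\zeta_0$ is constant, and enlarge $R$ to contain $\zeta_0$. Now put
\[
X=\sigma-\zeta_0,\qquad x_n=\zeta_0\bigl(\varphi(\sigma)^{j_n}-1\bigr),
\]
so that $R[[\Gamma]]=R[[X,Y]]$ and $x_n\to0$. Write $F=X^iG(X,Y)$ with $G(0,Y)\neq0$. By Weierstrass preparation, $v(G(0,y_n))$ is bounded for large $n$. As $x_n\to0$, it follows that $G(x_n,y_n)\neq0$ for large $n$, and hence that $x_n=0$. Thus $\varphi(\sigma)^{j_n}=1$ with $j_n\neq0$, so $\varphi(\sigma)$ is a root of unity.
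\end{proof}

\subsection{Katz's measure}

Let $p$ be an odd prime split in $K$, let $N$ be prime to $p$, and put $\mathcal{G}=\Gal(K(Np^\infty)/K)$. Fix an embedding $\ol\Q\hookrightarrow\bC_p$. For $\psi$ of positive odd type and conductor dividing $Np^\infty$, let $\widehat\psi\colon\mathcal{G}\to\bC_p^\times$ be the $p$-adic avatar of the algebraic Hecke character $\fa\mapsto\psi(\fa)\N\fa^{1/2}$.

\begin{thm}[Katz, de Shalit]\label{thm:katz}
There is a measure $\mu$ on $\mathcal{G}$, with values in a ring $R$ as above, such that for every such $\psi$,
\[
\int_{\mathcal{G}}\widehat\psi\,d\mu=0\quad\Longleftrightarrow\quad L(1/2,\psi)=0.
\]
\end{thm}

\begin{proof}
See \cite{Katz} and \cite[Thm.~II.4.14]{dS}. If $\psi$ has type $k$, then $\epsilon=\psi\N^{1/2}$ has infinity type $(a,b)=(\frac{1+k}{2},\frac{1-k}{2})$, which lies in the range of interpolation $0\leqslant-b<a$. The integral is the product of $L(0,\epsilon^{-1})=\ol{L(1/2,\psi)}$ with nonzero periods and constants, a Gauss sum, and finitely many Euler factors $1-z$. Each $z$ is zero or has complex absolute value $\N\fq^{-1/2}$ for a prime $\fq$, so these factors do not vanish.
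\end{proof}

\begin{proof}[Proof of Theorem~A]
We may assume that $N$ is prime to $p$. Suppose that $\psi_1,\psi_2,\dots$ are distinct characters of conductor dividing $Np^\infty$, each with an unforced central zero. By Theorem~B we may assume that their types $k_n$ are distinct.

Let $\Delta$ be the torsion subgroup of $\mathcal{G}$, which is finite, and put $\Gamma=\mathcal{G}/\Delta$. As $p$ is odd, $\Gamma=\Gamma^+\times\Gamma^-$, where $c$ acts on $\Gamma^\pm\simeq\Z_p$ by $\pm1$. Fix one character $\psi_0$ from the sequence, of type $k_0$, and put
\[
\varphi=\bigl(\widehat\psi_0/\widehat\psi_0^{\,c}\bigr)^{\#\Delta},\qquad d=k_0\cdot\#\Delta.
\]
Then $\varphi$ is a character of $\Gamma$, and it is the avatar of a Hecke character of infinity type $(d,-d)$. Since $\varphi^c=\varphi^{-1}$, it is trivial on $\Gamma^+$, and it has infinite order on $\Gamma^-$. Thus $\varphi(\sigma)$ is a root of unity only for $\sigma\in\Gamma^+$.

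Passing to a subsequence, we may assume that $\widehat\psi_n|_\Delta$ and $k_n\bmod 2d$ are independent of $n$. Then
\[
\widehat\psi_n=\widehat\psi_1\,\varphi^{j_n}\chi_n,\qquad j_n=(k_n-k_1)/2d,
\]
with $\chi_n$ a finite order character of $\Gamma$. Enlarge $R$ to contain the values of $\widehat\psi_1$ and $\varphi$, and let $F\in R[[\Gamma]]$ be the image of the measure $\widehat\psi_1\cdot\mu$. By Theorem~\ref{thm:katz}, $F(\varphi^{j_n}\chi_n)=0$ for all $n$.

We claim that for some $n$,
\begin{equation}\label{eq:acline}
L(1/2,\psi_n\chi)=0\quad\textrm{for every finite order character $\chi$ of $\Gamma/\Gamma^+$.}
\end{equation}
This is clear if $F=0$. Otherwise Lemma~\ref{lem:formal} applies. In case (ii) the element $\sigma$ generates $\Gamma^+$, so in both cases $\chi_n|_{\Gamma^+}$ is constant along a subsequence. Specializing $F$ at this character of $\Gamma^+$ gives a one-variable Iwasawa function with infinitely many zeros, which must vanish identically. Theorem~\ref{thm:katz} then gives \eqref{eq:acline} for every $n$ in the subsequence.

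By Theorem~B, all but finitely many of the zeros in \eqref{eq:acline} are forced. Choose $\chi$ such that $\psi_n\chi$ is self-dual with $W(\psi_n\chi)=-1$. Since $\chi^c=\chi^{-1}$, the character $\psi_n$ is self-dual too. It remains to compare the two root numbers.

The character $\chi$ has odd order and is trivial on norms, so it is trivial on $\A_\Q^\times$. It is also unramified outside $p$. If $v$ lies above a non-split prime $\ell$, then $\chi_v$ is trivial on $\Q_\ell^\times\cO_v^\times$, which has index at most $2$ in $K_v^\times$; hence $\chi_v=1$. If $\ell=vv^c$ splits, the two local components of a self-dual character $\psi$ are inverse to each other, and
\[
\varepsilon(1/2,\psi_v,e_\ell)\,\varepsilon(1/2,\psi_v^{-1},e_\ell)=\psi_v(-1).
\]
This is unchanged when $\psi$ is multiplied by $\chi$. Therefore $W(\psi_n)=W(\psi_n\chi)=-1$, and the central zero of $\psi_n$ is forced. This contradiction proves the theorem.
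\end{proof}

\section{Applications to elliptic curves}

Let $E/\Q$ have complex multiplication by an order in $K$, and let $\psi_E$ be its unitary Hecke character, which is self-dual of type $1$. We use the following case of Kato's theorem \cite[Cor.~14.3]{Kato}, whose proof for CM forms relies on work of Rubin: if $A/\Q$ is a quotient of the Jacobian of a modular curve $X_1(N)$ and $L(A,1)\neq0$, then $\Sel_{p^\infty}(A/\Q)$ is finite for every prime $p$.

\begin{prop}\label{prop:sel}
Let $P$ be a finite set of primes and let $p$ be any prime. For all but finitely many finite order characters $\chi$ of $\Gal(K^P/K)$ which are non-trivial on $\A_\Q^\times$, the Bloch--Kato Selmer group $\mathrm{H}^1_f(K,V_pE\otimes\chi)$ vanishes.
\end{prop}

\begin{proof}
We may assume that $P$ contains the primes of bad reduction. If $\psi$ is self-dual of odd type, its restriction to $\A_\Q^\times$ is odd and trivial on norms, so it is the quadratic character of $K/\Q$. Hence $\psi_E\chi$ is not self-dual when $\chi$ is non-trivial on $\A_\Q^\times$. By Theorem~B, for all but finitely many such $\chi$ we have
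\[
L(1/2,\psi_E\chi')\neq0\quad\textrm{for }\chi'\in\{\chi^{\pm1},(\chi^c)^{\pm1}\}.
\]
By Shimura's theorem, the abelian varieties $A$ attached to the weight $2$ newforms $\theta_{\psi_E\chi'}$ satisfy $L(A,1)\neq0$. By Kato's theorem, $\mathrm{H}^1_f(\Q,V_pA)=0$ for each of them. Over $\ol\Q_p$, the representation $\mathrm{Ind}_K^\Q(V_pE\otimes\chi)$ is a sum of two direct summands of these $V_pA$. The result follows from Shapiro's lemma.
\end{proof}

\begin{proof}[Proof of Corollaries~C and~D]
Let $F/K$ be a finite abelian extension. Then
\[
\corank_{\Z_p}\Sel_{p^\infty}(E/F)=\sum_{\chi}\dim\mathrm{H}^1_f(K,V_pE\otimes\chi),
\]
where $\chi$ runs over the characters of $\Gal(F/K)$. The Kummer map embeds the $\chi^{-1}$-eigenspace of $E(F)\otimes\ol\Q_p$ in the finite-dimensional space $\mathrm{H}^1_f(K,V_pE\otimes\chi)$. So Corollary~D follows from Proposition~\ref{prop:sel}.

For Corollary~C, take $P=\{p\}$, and let $K_\infty/K$ be a $\Z_p$-extension. A character trivial on $\A_\Q^\times$ satisfies $\chi^c=\chi^{-1}$. If infinitely many characters of $\Gal(K_\infty/K)$ have this property, then $K_\infty$ is Galois over $\Q$ and $c$ acts on $\Gal(K_\infty/K)$ by inversion, so $K_\infty$ is anticyclotomic. For every other $\Z_p$-extension, Proposition~\ref{prop:sel} shows that only finitely many characters of $\Gal(K_\infty/K)$ contribute to the sum above.
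\end{proof}

\end{document}
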